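\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage[vmargin=1in, hmargin=1.25in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}
\setenumerate[0]{label=(\alph*)}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{stepx}{Step}
\newenvironment{step}[1]{\renewcommand\thestepx{#1}\stepx}{\endstepx}
\newtheorem{claimx}{Claim}
\newenvironment{claim}[1]{\renewcommand\theclaimx{#1}\claimx}{\endclaimx}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\SMod}{SMod}
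\DeclareMathOperator{\Bur}{Bur}
\DeclareMathOperator{\rk}{rk}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\bH{\mathbb{H}}
\newcommand\bG{\mathbf{G}}
\newcommand\FP{\mathrm{FP}}
\newcommand\SI{\mathcal{SI}}
\newcommand\cI{\mathcal{I}}
\newcommand\cC{\mathcal{C}}
\newcommand\cD{\mathcal{D}}
\newcommand\cF{\mathcal{F}}
\newcommand\cM{\mathcal{M}}
\newcommand\cP{\mathcal{P}}
\newcommand\tS{\widetilde{S}}
\newcommand\oS{\overline{S}}
\newcommand\oD{\overline{D}}
\newcommand\oK{\overline{K}}
\newcommand\oV{\overline{V}}

\title{Abelian covers and the homology of the hyperelliptic Torelli group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine exactly which homology groups of the hyperelliptic Torelli group $\SI_g$ are
finitely generated: for $g \geq 2$, the group $\HH_k(\SI_g;\Z)$ is finitely generated if and only if
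$k \neq g-1$. The exceptional group was known to be infinitely generated, and we show that it is finitely
presented as a module over the symplectic monodromy group. We also decide finite generation in every
degree for the kernel of the Burau representation at $t=-1$. The main tool is a higher-degree hyperelliptic
version of a finiteness theorem of Minahan--Putman about the homology of abelian covers.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma_g$ be a closed oriented surface of genus $g \geq 2$ and let $\Mod_g$ be its mapping class group.
The Torelli group $\cI_g$ consists of the mapping classes that act trivially on $\HH_1(\Sigma_g)$. Fix a
hyperelliptic involution, and let $\SMod_g$ be its centralizer in $\Mod_g$. The {\em hyperelliptic Torelli group} is
$\SI_g = \SMod_g \cap \cI_g$. There is an exact sequence
\[1 \longrightarrow \SI_g \longrightarrow \SMod_g \longrightarrow \Gamma_g \longrightarrow 1,\]
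and A'Campo \cite{ACampo} proved that $\Gamma_g$ contains the level-$2$ subgroup of $\Sp_{2g}(\Z)$. The group $\SI_g$
is the fundamental group of each component of the branch locus of the period map on Torelli space \cite{Hain}.
In this paper, we decide for every $g$ and $k$ whether $\HH_k(\SI_g)$ is finitely generated.

\subsection{Homology of the Torelli group}

Johnson \cite{Johnson} showed that $\cI_g$ is finitely generated when $g \geq 3$. Minahan--Putman
\cite{MPAbelian, MPH2} showed that $\HH_2(\cI_g;\Q)$ is finite-dimensional when $g \geq 5$. Gaifullin then proved that
$\HH_k(\cI_g)$ is finitely generated for $k \leq g-2$ \cite{GaifullinStable} and for $(g,k) = (3,2)$ \cite{GaifullinThree}.
It is infinitely generated for $2g-3 \leq k \leq 3g-5$ \cite{BBM, GaifullinInfinite}. For $g \geq 4$, these results leave a
gap between the two ranges.

\subsection{Homology of the hyperelliptic Torelli group}

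Mess \cite{Mess} proved that $\SI_2 = \cI_2$ is free of infinite rank, and Brendle--Margalit--Putman \cite{BMP} proved that
$\SI_g$ is generated by symmetric separating twists. The basic result about its homology is due to
Brendle--Childers--Margalit \cite[Main Theorems 1 and 2]{BCM}:
\begin{equation}
\label{eqn:bcm}
\text{$\SI_g$ has cohomological dimension $g-1$, and $\HH_{g-1}(\SI_g)$ is infinitely generated.}
\end{equation}
Spiridonov \cite{Spiridonov} found an explicit infinite linearly independent family in $\HH_2(\SI_3)$. These papers leave open
the degrees $1 \leq k \leq g-2$. The case $k=1$ is part of \cite[Question 11.6]{MW}.

\subsection{Main theorems}

We prove that for $\SI_g$ there is no gap:

\begin{maintheorem}
\label{maintheorem:fg}
For $g \geq 2$, the group $\HH_k(\SI_g)$ is finitely generated if and only if $k \neq g-1$.
\end{maintheorem}

Since this reaches all the way to the cohomological dimension, it also controls the exceptional group. Recall that a
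module has type $\FP_\infty$ if it has a resolution by finitely generated free modules.

\begin{maintheorem}
\label{maintheorem:top}
For $g \geq 2$, the $\Z[\Gamma_g]$-module $\HH_{g-1}(\SI_g)$ has type $\FP_{\infty}$. In particular, it is finitely presented.
\end{maintheorem}

Let $\Bur_n$ be the kernel of the reduced Burau representation of the $n$-strand braid group at $t=-1$.

\begin{maintheorem}
\label{maintheorem:burau}
For $n \geq 5$, the group $\HH_k(\Bur_n)$ is infinitely generated if and only if
$\lfloor (n-3)/2 \rfloor \leq k \leq \lfloor n/2 \rfloor$.
\end{maintheorem}

\begin{remark}
The infinite generation in Theorems \ref{maintheorem:fg} and \ref{maintheorem:burau} comes from \cite{BCM}. Our contribution is
finite generation in all the remaining degrees, which we also prove for many twisted coefficients
(Theorem \ref{theorem:general}). We make no claim about generators or presentations for $\SI_g$ itself.
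\end{remark}

\subsection{Abelian covers}

Gaifullin \cite{GaifullinStable} uses the complex of homologous curves to show that transvections act unipotently on
$\HH_k(\cI_g)$, and then applies the bounded generation of $\Sp_{2g}(\Z)$. We borrow his second step. The first is not available
here, since distinct disjoint curves on the quotient sphere never have homologous nonseparating lifts.

Our substitute comes from Minahan--Putman \cite{MPAbelian}. They consider the first rational homology $\cC$ of the universal abelian cover of a surface with one
boundary component. Although $\cC$ is infinite-dimensional, they prove that the first homology of the Torelli group with coefficients in $\cC$ is
finite-dimensional. We take two ideas from their proof:
\begin{itemize}
\item $\cC$ is the homology of the kernel of a split Birman exact sequence of Torelli groups, with the deck group acting by point-pushing; and
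\item a push around a simple loop is a difference of two Dehn twists, each of which is central in a large subgroup.
\end{itemize}
With them we prove a hyperelliptic version of their theorem in all degrees up to $g-2$ (Proposition \ref{proposition:cover}). Their explicit calculation
with the Reidemeister pairing is special to degree $1$. We replace it by an induction that trades genus for boundary components that can be pushed.

This proposition describes the stabilizer of a nonseparating curve in one more degree than induction on the genus provides. That extra degree is what gives the exact range in
Theorem \ref{maintheorem:fg}.

\subsection{Outline}

There are three parts. Part \ref{part:1} introduces a class of groups suited to induction and reduces the main theorems to two statements.
The first, about capping a boundary component, is proved in Part \ref{part:2}. The second, about transvections, is proved in Part \ref{part:3}.

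\subsection{Notation and conventions}

Homology has integer coefficients unless others are shown. A module is called finitely generated if it is so as an abelian group; otherwise we name the group
or ring over which it is generated. Curves are simple and closed, and curves and subsurfaces are taken up to isotopy. A curve is essential if it is neither
nullhomotopic nor boundary-parallel. The Dehn twist about $\gamma$ is $T_\gamma$. We often use the fact that a group element commuting with a subgroup $G$ acts on $\HH_*(G;V)$ through its action
on $V$, and acts trivially if it lies in $G$.

\part{Holed spheres and the homology of the hyperelliptic Torelli group}
\label{part:1}

We define our groups in \S \ref{section:holed} and collect some algebra in \S \ref{section:algebra}. In \S \ref{section:mainproofs} we state the two
technical theorems and deduce the main theorems from them.

\section{Holed spheres and the Birman exact sequence}
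\label{section:holed}

\subsection{Definitions}

A {\em holed sphere} is a compact connected oriented surface $S$ of genus $0$ whose boundary components, called {\em holes}, are labeled odd or even. We
require that there be $2h+2$ odd holes for some $h = h(S) \geq 0$. Glue a once-marked disk to each odd hole and a twice-marked disk to each even hole. Let
$\Sigma(S)$ be the double cover of the resulting sphere branched over the marked points, and let $\tS \subset \Sigma(S)$ be the preimage of $S$. Set
$H(S) = \HH_1(\Sigma(S);\Q)$, with intersection form $\omega$.

Let $\SMod(S)$ consist of the mapping classes of $S$ that have a lift to $\tS$ fixing $\partial \tS$ pointwise. It has finite index in $\Mod(S)$, which is the
product of a pure braid group and a free abelian group. Hence $\SMod(S)$ has a finite classifying space. Extending lifts by the identity gives
\[\rho\colon \SMod(S) \longrightarrow \Sp(H(S)).\]
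Let $\SI(S)$ be the kernel of $\rho$ and let $\Gamma(S)$ be its image.

A curve $\gamma$ is {\em even} if each side of it has an even number of odd holes, and {\em odd} otherwise. An even curve has two lifts, with homology classes $\pm [\gamma]$.
With the appropriate convention for twists,
\[\rho(T_\gamma) = \tau_{[\gamma]}, \quad \text{where} \quad \tau_v(z) = z + 2\omega(v,z) v.\]
If $\gamma$ is odd, then $T_\gamma^2 \in \SI(S)$. Let $C = C(S)$ be the span of the classes of the even holes. The image of $\HH_1(\tS;\Q)$ in $H(S)$ is $C^{\perp}$, and it is
spanned by classes of even curves. Thus $\Gamma(S)$ lies in the group $\bG(S) < \Sp(H(S))$ of elements fixing $C$ pointwise.

Suppose that $S$ has no even holes. Then $\HH_1(\Sigma(S);\Z/2)$ is the group of sets of holes of even size, modulo complementation. The intersection form is the parity of the
intersection of two sets, and $[\gamma]$ reduces to the set of holes on one side of $\gamma$.

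\subsection{Unipotent elements}

For $y,v \in H(S)$ with $\omega(y,v) = 0$, define $E(y,v) \in \Sp(H(S))$ by
\[E(y,v)(z) = z + 2\omega(y,z) v + 2\omega(v,z) y.\]
This is symmetric in $y$ and $v$, and $E(y,y) = \tau_y^2$. The elements $E(y,v)$ with $y,v$ in a fixed isotropic subspace commute. Direct calculation gives
\begin{align}
\tau_{y+v} &= \tau_y \tau_v E(y,v) = \tau_v E(y,v+y/2), \label{eqn:sum}\\
[E(y,v),E(y',v')] &= E(y,2\omega(v,v')y'), \label{eqn:commutator}
\end{align}
where in \eqref{eqn:commutator} we assume that $y$ and $y'$ are orthogonal to each of $y,y',v,v'$.

\subsection{Subsurfaces}

By a {\em disk} in $S$ we mean one of the two subsurfaces bounded by an essential curve. For a disk $D$, let $|D|$ be the number of holes of $S$ that it contains. Let
$H_D \subset H(S)$ be the image of the homology of the part of $\Sigma(S)$ lying over that side of the curve. A {\em system} is a nonempty set $\phi$ of disjoint disks. Let $S_\phi$ be the
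closure of their complement, with each new hole labeled by its parity as a curve. We only use $S_\phi$ when it has an odd hole, so that it is a holed sphere. We have
$\SMod(S_\phi) < \SMod(S)$. If the disks contain only odd holes, then
\begin{equation}
\label{eqn:drop}
h(S_\phi) = h(S) - \sum\nolimits_{D \in \phi} \lfloor |D|/2 \rfloor.
\end{equation}

\begin{lemma}
\label{lemma:subsurface}
The space $C(S_\phi)^{\perp}$ is identified with the orthogonal complement of $\sum_{D \in \phi} H_D$ in $H(S)$. There is an inclusion
$\bG(S_\phi) \hookrightarrow \bG(S)$ that is compatible with $\rho$ and takes $E(y,v)$ to $E(y,v)$. In particular, $\SI(S_\phi) = \SMod(S_\phi) \cap \SI(S)$.
\end{lemma}
\begin{proof}
In both $\Sigma(S)$ and $\Sigma(S_\phi)$, the complement of $\tS_\phi$ has exactly one component for each hole of $S_\phi$. The maps from $\HH_1(\tS_\phi;\Q)$ to
$H(S)$ and to $H(S_\phi)$ therefore have the same kernel, which gives the first assertion. An element of $\bG(S_\phi)$ has the form
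$z \mapsto z + \sum \omega(u_i,z) v_i$ for a unique tensor $\sum u_i \otimes v_i$ with $u_i,v_i \in C(S_\phi)^{\perp}$, and the same formula defines an element of $\bG(S)$. For a mapping class
supported on $\tS_\phi$, in either closed surface this tensor is the image of the variation map $\HH_1(\tS_\phi,\partial \tS_\phi) \rightarrow \HH_1(\tS_\phi)$.
\end{proof}

\subsection{Capping an even hole}
\label{section:capping}

Let $e$ be an even hole with class $c$, and let $\oS$ be the result of gluing an unmarked disk to $e$. Then $H(\oS) = c^{\perp}/c$. Let $S' \subset S$ be the result of cutting along an arc from $e$ to an odd hole.
The inclusion $S' \hookrightarrow \oS$ is isotopic to a homeomorphism, so it splits the map $\SMod(S) \rightarrow \SMod(\oS)$. Writing $B$ for the kernel and setting $F = B \cap \SI(S)$, we get
\[\SMod(S) = B \rtimes \SMod(S') \quad \text{and} \quad \SI(S) = F \rtimes \SI(S').\]
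This is a form of the split Birman exact sequence of Brendle--Margalit \cite{BMPushing}.

The group $A = \rho(B) \cong B/F$ lies in the kernel $\{E(c,v) \mid v \in C^{\perp}\}$ of $\bG(S) \rightarrow \bG(\oS)$. If $\gamma$ and $\gamma'$ are even curves that bound a pair of pants with $e$, then
$T_{\gamma'} T_{\gamma}^{-1}$ lies in $B$ and maps to $\tau_c E(c,\pm[\gamma])$. Since the $[\gamma]$ span $C^{\perp}$, we deduce:
\begin{equation}
\label{eqn:agens}
\parbox{0.85\textwidth}{the images of $T_e$ and of finitely many pushes $T_{\gamma'} T_\gamma^{-1}$ generate a finite-index subgroup of the integer points of $\{E(c,v) \mid v \in C^{\perp}\}$.}
\end{equation}

\begin{lemma}
\label{lemma:arithmetic}
The group $\Gamma(S)$ has finite index in the integer points of $\bG(S)$. It has type $\FP_\infty$ and contains a positive power of each unipotent element of $\bG(S)$.
\end{lemma}
\begin{proof}
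When there are no even holes, the first assertion is A'Campo's theorem \cite{ACampo}. The general case follows from \eqref{eqn:agens} by induction on the number of even holes. Thus $\Gamma(S)$ is an extension of a finite-index
subgroup of $\Sp_{2h}(\Z)$ by a finitely generated nilpotent group, and both have type $\FP_\infty$ \cite{BorelSerre}. Finally, a rational unipotent matrix has an integral power.
\end{proof}

\section{Quasi-unipotent actions}
\label{section:algebra}

\subsection{Small elements}

Let $\Theta$ be a finite set of commuting automorphisms of an abelian group $M$. Call $m \in M$ {\em $\Theta$-small} if it is killed by $\prod_{\theta \in \Theta} (\theta^n-1)^n$ for some $n \geq 1$, and call $M$
$\Theta$-small if all its elements are. Thus a finitely generated $M$ is $\theta$-small exactly when $\theta$ acts quasi-unipotently. Replacing the $\theta$ by nonzero powers does not change this notion, so we also use it when only a power
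of each $\theta$ acts on $M$. By Lemma \ref{lemma:arithmetic}, this covers unipotent elements of $\bG(S)$ and modules over $\Gamma(S)$.

Small modules are closed under subquotients, extensions, and direct sums. An element is $\Theta$-small exactly when, modulo each prime containing its annihilator in the Laurent polynomial ring, some $\theta \in \Theta$
becomes a root of unity. It follows that:
\begin{equation}
\label{eqn:adjust}
\parbox{0.85\textwidth}{if $\theta'$ commutes with $\Theta$ and $M$ is $\theta'$-small, then multiplying elements of $\Theta$ by powers of $\theta'$ does not change which elements of $M$ are $\Theta$-small.}
\end{equation}

\subsection{Heisenberg groups}

The next lemma is an elementary relative of Bernstein's inequality for quantum tori; compare \cite{McConnellPettit}.

\begin{lemma}
\label{lemma:heisenberg}
Let $N$ be a finitely generated nilpotent group of class at most $2$ and let $M$ be an $N$-module. For $u \in N$, let $M(u)$ be the submodule generated by the elements whose $\langle u \rangle$-orbit spans a finitely generated group.
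Then $M(u) \cap M(u')$ is $[u,u']$-small for all $u,u' \in N$.
\end{lemma}
\begin{proof}
Let $R$ be the group ring of the center of $N$. The conjugates of $u$ are central multiples of $u$, so each element of $M(u)$ is killed by a monic polynomial in $u$ over $R$. The same holds for $u'$.

Let $M'$ be the quotient of $M(u) \cap M(u')$ by its $[u,u']$-small elements, and suppose that $M' \neq 0$. Since $R$ is Noetherian, there is an ideal $\mathfrak{p}$ that is maximal among annihilators of nonzero elements of $M'$. It is prime, and the
$N$-submodule killed by $\mathfrak{p}$ is torsion-free over $R/\mathfrak{p}$. Tensor this submodule with an algebraic closure of the fraction field of $R/\mathfrak{p}$. We obtain a nonzero vector space on which $u$ and $u'$ act locally finitely and $[u,u']$ acts by a
scalar of infinite order. Take an eigenvector of $u$. Its images under the powers of $u'$ are eigenvectors of $u$ with distinct eigenvalues, contradicting the local finiteness of $u'$.
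\end{proof}

\begin{corollary}
\label{corollary:fgsmall}
If $h(S) \geq 2$ and $x \in C(S)^{\perp}$, then every $\Gamma(S)$-module that is finitely generated as an abelian group is $\tau_x$-small.
\end{corollary}
\begin{proof}
Choose $v,v' \in C^{\perp} \cap x^{\perp}$ with $\omega(v,v') \neq 0$. Apply Lemma \ref{lemma:heisenberg} and \eqref{eqn:commutator} to powers of $E(x,v)$ and $E(x,v')$.
\end{proof}

\subsection{Uniform modules}

Let $U < \bG(S)$ be a group of unipotent elements of class at most $2$, and set $N = U \cap \Gamma(S)$. A nonzero module is {\em uniform} if any two nonzero submodules have nonzero intersection. Since $\Z[N]$ is Noetherian, every nonzero $N$-module has a
uniform submodule.

Fix a uniform $N$-module $M_0$. Call $u \in U$ {\em active} if $M_0$ has no nonzero $u$-small elements. Call an $N$-module {\em negligible} if no nonzero submodule of $M_0$ is isomorphic to a subquotient of it.

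\begin{lemma}
\label{lemma:uniform}
The following hold:
\begin{enumerate}
\item If $u,u' \in U$ are inactive, then so is $[u,u']$.
\item Negligible modules are closed under subquotients, extensions, and direct sums.
\item A module is negligible if it has a generating set each member of which is $\Theta$-small for some finite set $\Theta$ of commuting active elements.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), replace $u$ and $u'$ by powers lying in $N$. The submodules $M_0(u)$ and $M_0(u')$ are nonzero, so they intersect nontrivially, and Lemma \ref{lemma:heisenberg} applies.

For (b), suppose that $0 \neq M_1 \subset M_0$ is a subquotient of an extension of $M''$ by $M'$. Then either a nonzero submodule of $M_1$ is a subquotient of $M'$, or $M_1$ is a subquotient of $M''$. Taking $M_1$ cyclic reduces direct sums to finite ones.

For (c), we may assume by (b) that there is one generator. The $N$-conjugates of elements of $\Theta$ are active and commute with one another. Each element of the module is therefore killed by a product of operators $\theta^n-1$ with $\theta$ active. Such a product is injective on $M_0$.
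\end{proof}

\subsection{Two finiteness lemmas}

A group acts {\em nilpotently} on a module if a power of its augmentation ideal kills the module.

\begin{lemma}
\label{lemma:nilpotent}
Let a finitely generated nilpotent group $A$ act on a finitely generated abelian group $M$. If some finite-index subgroup of $A$ is generated by elements acting quasi-unipotently, then some finite-index subgroup acts nilpotently.
\end{lemma}
\begin{proof}
Replace the generators by powers that are unipotent on $M \otimes \Q$ and trivial on the torsion of $M$. Since $A$ is nilpotent, these still generate a finite-index subgroup. The unipotent elements of a nilpotent linear group form a subgroup, so Kolchin's theorem applies.
\end{proof}

\begin{lemma}
\label{lemma:module}
Let $1 \rightarrow I \rightarrow G \rightarrow \Gamma \rightarrow 1$ be exact, where $G$ has a finite classifying space and $\Gamma$ has type $\FP_\infty$. Let $V$ be a $G$-module that is finitely generated as an abelian group.
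\begin{enumerate}
\item If $\HH_i(I;V)$ is finitely generated for $i<k$, then $\HH_k(I;V)$ is finitely generated over $\Z[\Gamma]$.
\item If $\HH_i(I;V)$ is finitely generated for $i \neq k$, then $\HH_k(I;V)$ has type $\FP_\infty$ over $\Z[\Gamma]$.
\end{enumerate}
\end{lemma}
\begin{proof}
The groups $\HH_*(I;V)$ are the homology of a bounded complex whose terms are finite sums of copies of the induced module $\Z[\Gamma] \otimes V$. These terms have type $\FP_\infty$. Since $\Gamma$ has type $\FP_\infty$, so does each $\Gamma$-module that is finitely generated as an abelian group.
If two terms of a short exact sequence have type $\FP_\infty$, then so does the third. Working up from degree $0$, we find that the module of $k$-cycles has type $\FP_\infty$, which gives (a). For (b), work down from the top degree to see that the module of $k$-boundaries does too.
\end{proof}

\section{Proofs of main theorems}
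\label{section:mainproofs}

\subsection{The general theorem}

An $\SMod(S)$-module $V$ is {\em tame} if it is a finitely generated abelian group and $T_\gamma^2$ acts quasi-unipotently for every curve $\gamma$, including the holes. Restrictions of tame modules to the groups $\SMod(S_\phi)$ are tame. Since twists about holes are central, we have:
\begin{equation}
\label{eqn:holes}
\text{if $V$ is tame and $c$ is the class of an even hole, then $\HH_*(\SI(S);V)$ is $\tau_c$-small.}
\end{equation}
Our induction needs all tame modules, even if one only cares about $V = \Z$.

\begin{theorem}
\label{theorem:general}
Let $S$ be a holed sphere. For every tame $V$ and every $k \leq h(S)-2$, the group $\HH_k(\SI(S);V)$ is finitely generated.
\end{theorem}

We deduce this from the following two results, which are proved in Parts \ref{part:2} and \ref{part:3}. Note that the range in the first is one larger than the range in Theorem \ref{theorem:general}.

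\begin{theorem}
\label{theorem:cap}
Let $S'$ be obtained from $S$ by cutting along an arc from an even hole to an odd hole. Assume that Theorem \ref{theorem:general} holds for $S'$. Then for $V$ tame and $k \leq h(S)-1$, the map
$\HH_k(\SI(S');V) \rightarrow \HH_k(\SI(S);V)$ has finitely generated cokernel.
\end{theorem}

\begin{theorem}
\label{theorem:transvection}
Let $S$ have no even holes, and let $g = h(S) \geq 2$. Assume that Theorem \ref{theorem:general} holds for all holed spheres with $h<g$. Let $x \in \HH_1(\Sigma(S))$ be congruent mod $2$ to the class of a curve surrounding two holes. Then for $V$ tame and
$k \leq g-2$, the module $\HH_k(\SI(S);V)$ is $\tau_x$-small.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{theorem:general}, assuming Theorems \ref{theorem:cap} and \ref{theorem:transvection}]
We induct on $h(S)$, then on the number of even holes, and then on $k$. There is nothing to prove for $h(S) \leq 1$. If $S$ has an even hole, then Theorem \ref{theorem:cap} gives the inductive step. Assume that it has none, and set $g = h(S)$ and $M = \HH_k(\SI(S);V)$.

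Let $v \in \HH_1(\Sigma(S))$ be primitive. Some pair of holes lies on one side of the partition given by $v$ mod $2$. The class of a curve surrounding this pair has even intersection with $v$, so it is congruent mod $2$ to some $x$ with $\omega(x,v)=0$. Theorem \ref{theorem:transvection} applies
to $x$ and to $x \pm 2v$. Since $\tau_{x+2v} \tau_{x-2v} = \tau_x^2 \tau_v^8$, it follows from \eqref{eqn:adjust} that $M$ is $\tau_v$-small.

Let $M'$ be the $\Sp_{2g}(\Z)$-module induced from $M$. It is $t$-small for each transvection $t$, and Lemma \ref{lemma:module} shows that it is finitely generated over $\Z[\Sp_{2g}(\Z)]$. A theorem of Tavgen \cite{Tavgen}, in the form used in \cite{GaifullinStable}, says that for $g \geq 2$ there are
transvections $t_1,\ldots,t_m$ with $\Sp_{2g}(\Z) = \langle t_1 \rangle \cdots \langle t_m \rangle$. The $\langle t_i \rangle$-translates of a finitely generated subgroup of $M'$ span a finitely generated subgroup. Applying this $m$ times shows that $M'$, and hence $M$, is finitely generated.
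\end{proof}

\subsection{The three main theorems}

\begin{proof}[Proof of Theorem \ref{maintheorem:fg}]
By \eqref{eqn:bcm}, we only need to treat $k \leq g-2$. Let $S$ have $2g+2$ odd holes and no even ones. Elements of $\SI_g$ fix each branch point, since they act trivially on mod-$2$ homology. The Birman--Hilden theorem \cite{BirmanHilden} identifies $\SMod_g$ modulo the involution with the mapping class group of the marked sphere.
It follows that $\SI(S) \rightarrow \SI_g$ is surjective and that its kernel $Z$ consists of products of twists about holes. Thus $Z$ is central and free abelian of finite rank. The Hochschild--Serre spectral sequence has
$E^2_{pq} = \HH_p(\SI_g) \otimes \wedge^q Z$. The group $E^{\infty}_{k0}$ is finitely generated by Theorem \ref{theorem:general}, and by induction on $k$ the differentials leaving $E^2_{k0}$ have finitely generated targets. Hence $\HH_k(\SI_g)$ is finitely generated.
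\end{proof}

\begin{proof}[Proof of Theorem \ref{maintheorem:top}]
The level-$4$ subgroup $G$ of $\SMod_g$ embeds with finite index in the pure mapping class group of the marked sphere, so it has a finite classifying space. Apply Theorem \ref{maintheorem:fg} and Lemma \ref{lemma:module}(b) to $\SI_g \lhd G$. Type $\FP_\infty$ passes from
the finite-index subgroup $G/\SI_g$ to $\Gamma_g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{maintheorem:burau}]
Set $g = \lfloor (n-1)/2 \rfloor$, so $g-1 = \lfloor (n-3)/2 \rfloor$. Let $P$ be the stabilizer in $\SI_{g+1}$ of a symmetric nonseparating curve. By \cite[\S 5]{BCM}, the group $P$ retracts onto $\SI_g$, and
\[\Bur_{2g+1} \cong \SI_g \times \Z \quad \text{and} \quad \Bur_{2g+2} \cong P \times \Z.\]
If $S$ has $2g+2$ odd holes and one even hole, then $\SI(S)$ is a central extension of $P$ by a free abelian group of finite rank. The proof of Theorem \ref{maintheorem:fg} therefore shows that $\HH_k(\Bur_n)$ is finitely generated for $k \leq g-2$. Since $\Bur_n$ retracts onto $\SI_g \times \Z$, its homology is
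infinitely generated in degrees $g-1$ and $g$. Finally, \cite{BCM} shows that $\Bur_n$ has cohomological dimension $\lfloor n/2 \rfloor \leq g+1$ and has infinitely generated homology in that degree.
\end{proof}

\part{Pushing even holes}
\label{part:2}

This part proves Theorem \ref{theorem:cap}. After preliminaries in \S \ref{section:disks}, we show in \S \ref{section:many} and \S \ref{section:one} that pushing an even hole acts quasi-unipotently on homology in a range of degrees. In \S \ref{section:cover} we apply this to the abelian cover.

From now on $V$ is a tame module and $\cI = \SI(S)$. For a chain complex $K$ of $\cI$-modules, write $\bH_k(K) = \HH_k(\cI;K \otimes V)$. For a simplicial complex or pair, $\bH_k$ is applied to its chain complex.

\section{Complexes of disks}
\label{section:disks}

\subsection{Trees of lifts}
\label{section:trees}

Let $\oS$ be obtained by capping a hole $z$ of $S$, and assume that $\oS$ has at least four holes. The curves that remain essential in $\oS$ span a subcomplex of the curve complex of $S$, and this subcomplex maps to the curve complex of $\oS$. Kent--Leininger--Schleimer
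\cite[Theorem 7.1]{KLS} proved that the preimage of every point is a tree. In particular, the curves mapping to a given essential curve, which we call its {\em lifts to $S$}, are the vertices of a tree. Two lifts are adjacent when they bound a pair of pants with $z$.

\subsection{Connectivity}

Let $X$ be a proper subset of the holes of $S$. Let $\cD(X)$ be the simplicial complex whose vertices are the disks with all their holes in $X$, and whose simplices are sets of disks that are pairwise nested or disjoint. For $w \in X$, let $\cD_w(X)$ be the full subcomplex on the disks containing $w$.
The proof of the next lemma is Harer's argument for curve complexes \cite{Harer}. It makes no use of the labels.

\begin{lemma}
\label{lemma:connectivity}
Both $\cD(X)$ and $\cD_w(X)$ are $(|X|-4)$-connected. If at least two holes lie outside $X$, then they are $(|X|-3)$-connected.
\end{lemma}
\begin{proof}
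We induct on $|X|$. The first nonvacuous cases only assert nonemptiness, which is clear. For the inductive step, cap a hole $z \in X$ other than $w$. Call a vertex exceptional if its boundary curve becomes inessential. Exceptional vertices exist, and no two are adjacent.
By \S \ref{section:trees}, the full subcomplex on the other vertices maps by a homotopy equivalence to the corresponding complex for $X \setminus \{z\}$. The link of each exceptional vertex maps isomorphically to that complex. Our complex is therefore homotopy equivalent to the join of the smaller complex with a nonempty
discrete set.
\end{proof}

\subsection{The rank filtration}
\label{section:filtration}

Let $G < \SMod(S)$. A {\em disk complex} for $G$ is a nonnegatively graded chain complex $K = \bigoplus_\phi K_\phi$ of free abelian groups, indexed by a set of systems, with an action of $G$ such that
\begin{itemize}
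\item $f(K_\phi) = K_{f(\phi)}$ for $f \in G$; and
\item $G \cap \SMod(S_\phi)$ acts trivially on $K_\phi$.
\end{itemize}

These arise as follows. The {\em rank} of a system is $\rk \phi = \sum_{D \in \phi} (|D|-1)$. The maximal disks of a simplex of $\cD(X)$ form its {\em outer system}, and deleting a maximal disk lowers the rank of the outer system. A $G$-invariant full subcomplex $\cP$ of $\cD(X)$ is thus filtered by this rank, and the associated graded of its
chain complex is a disk complex.

Let $\cP_{<D}$ be the full subcomplex on the vertices of $\cP$ properly contained in $D$. Then $K_\phi$ is the tensor product over $D \in \phi$ of the augmented chain complexes of the $\cP_{<D}$, shifted so that the simplex $\phi$ has its usual degree. Apply Lemma \ref{lemma:connectivity} inside each $D$, where exactly one hole lies outside $X$. We get:
\begin{equation}
\label{eqn:rankbound}
\parbox{0.85\textwidth}{if each $\cP_{<D}$ equals $\cD(X)_{<D}$ or $\cD_w(X)_{<D}$, then $K_\phi$ has no homology in degrees below $\rk \phi - 1$.}
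\end{equation}

\begin{lemma}
\label{lemma:stratum}
Let $K$ be a disk complex for a group $G$ containing $\cI$. Then
\[\bH_k(K) = \bigoplus\nolimits_{\phi} \HH_k(\cI_\phi; K_\phi \otimes V),\]
where $\phi$ runs over representatives of the $\cI$-orbits and $\cI_\phi$ is the stabilizer. Assume that $K_\phi$ has no homology in degrees below $d$. Let $\Theta \subset \bG(S_\phi)$ be a finite set of commuting unipotent elements with powers in $\rho(G)$. If $\HH_q(\SI(S_\phi);V)$ is $\Theta$-small for $q \leq k-d$, then the
summand for $\phi$ is $\Theta$-small.
\end{lemma}
\begin{proof}
The decomposition is Shapiro's lemma. By the K\"{u}nneth theorem, $\HH_q(\SI(S_\phi);K_\phi \otimes V)$ is $\Theta$-small for $q \leq k$. The group $\cI_\phi$ normalizes $\SMod(S_\phi)$, so Lemma \ref{lemma:subsurface} gives
$[\SMod(S_\phi),\cI_\phi] \subset \SI(S_\phi)$. Hence $G \cap \SMod(S_\phi)$ acts on the Hochschild--Serre spectral sequence of $\SI(S_\phi) \lhd \cI_\phi$, and on the $E^2$-page it acts only through the coefficients. All terms of total degree $k$ are therefore $\Theta$-small.
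\end{proof}

\subsection{Restoring capped holes}

Let $\oS$ be obtained by capping some even holes of $S$. For a disk $D$ in $S$ lifting a disk $\oD$ in $\oS$, let $m(D)$ be the number of capped holes in $D$.

\begin{lemma}
\label{lemma:lift}
Let $G < \SMod(S)$, and let $\oK$ be a disk complex for the image of $G$ in $\SMod(\oS)$ that is indexed by single disks. In the derived category of $G$-modules, $\oK$ is a finite iterated extension of disk complexes for $G$. Each summand $K_D$ of these complexes
is the tensor product of $\oK_{\oD}$ with a free abelian group placed in degree $m(D)$.
\end{lemma}
\begin{proof}
By induction, it is enough to treat one capped hole $e$. In the tree of lifts of $\oD$, each edge joins a disk containing $e$ to a smaller disk not containing $e$. For a lift $D$ containing $e$, let $W_D$ be the group of integer combinations of its neighbors with coefficient sum $0$.
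Since the tree is contractible, the sequence
\[0 \longrightarrow \bigoplus\nolimits_{D \supset e} W_D \longrightarrow \bigoplus\nolimits_{D \not\supset e} \Z \longrightarrow \Z \longrightarrow 0\]
is exact. The neighbors of a lift $D$ containing $e$ lie inside $D$, so $\SMod(S_D)$ acts trivially on $W_D$. Now tensor with $\oK_{\oD}$ and sum over $\oD$.
\end{proof}

\section{Several even holes}
\label{section:many}

Let $e_1,\ldots,e_r$ be distinct even holes of $S$, where $r \geq 2$, and let $c_i$ be the class of $e_i$. There may be other even holes. Set $f(2)=1$, and choose any $f(j) \in \{1,2\}$ for $3 \leq j \leq r$. Define
\[Y_j = \Big\{c_j \pm c_{f(j)} + \sum_{i>j} \epsilon_i c_i \;\Big|\; \epsilon_i \in \{-1,0,1\}\Big\}, \qquad Y = \bigcup_{j=2}^r Y_j, \qquad \Theta = \{\tau_y \mid y \in Y\}.\]
The goal of this section is the following, in which each listed hole counts as much as one unit of genus.

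\begin{proposition}
\label{proposition:many}
The module $\HH_k(\SI(S);V)$ is $\Theta$-small for $k \leq h(S)+r-2$.
\end{proposition}

Let $U < \bG(S)$ be the subgroup acting trivially on $C^{\perp}/C$. It is unipotent of class at most $2$, and $\tau_y$ is central in it for $y \in C$. Set $N = U \cap \Gamma(S)$ and $G = \rho^{-1}(N)$.

\subsection{One degree for each hole}

For $2 \leq j \leq r+1$, let $B_j < G$ be the kernel of the map that caps $e_j,\ldots,e_r$. Thus $B_{r+1} = 1$. The next lemma is a variant of the nonresonance vanishing theorems for hyperplane arrangements; compare \cite{CDO}.

\begin{lemma}
\label{lemma:birman}
Let $K$ be a nonnegatively graded complex of free abelian groups with an action of $G$ that is trivial on $B_j$ and on the twists about even holes. If $K$ has no homology in degrees below $d$, then $\bH_k(K)$ is $\Theta$-small for $k \leq d+r-j$.
\end{lemma}
\begin{proof}
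As in \eqref{eqn:holes}, the module $\bH_k(K)$ is $\tau_{c_i}$-small. By \eqref{eqn:adjust} we may replace $\Theta$ by
\[\Theta' = \{\tau_y \tau_{c_{f(i)}}^{-1} \mid 2 \leq i \leq r,\ y \in Y_i\}.\]
Let $L$ be obtained from $\Z[N]$ by inverting the central elements $\theta^n-1$, where $\theta \in \Theta'$, $n \geq 1$, and $\theta^n \in N$. Set $\Lambda = V \otimes L$. Shapiro's lemma gives $\bH_k(K) = \HH_k(G;K \otimes V \otimes \Z[N])$. Since localization is exact, we must show that
$\HH_k(G;K \otimes \Lambda) = 0$. By the K\"{u}nneth theorem and the Hochschild--Serre spectral sequence, it suffices to prove that
\begin{equation}
\label{eqn:birmanvanish}
\HH_q(B_j;\Lambda) = 0 \quad \text{for $q \leq r-j$.}
\end{equation}

We use downward induction on $j$, starting from the vacuous case $j=r+1$. Let $D_0$ be a disk whose only holes are $e_j$ and $e_{f(j)}$, and let $\oD$ be its image after capping $e_{j+1},\ldots,e_r$. For each lift $D$ of $\oD$, set
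\[p_D = T_{\partial D} T_{e_{f(j)}}^{-1},\]
where $\partial D$ is the essential curve bounding $D$. These elements lie in $B_j$ and agree modulo $B_{j+1}$. Let $J = \langle B_{j+1}, p_{D_0} \rangle$, so $J/B_{j+1} \cong \Z$.

The holes of a lift $D$ are $e_j$, $e_{f(j)}$, and some of the $e_i$ with $i>j$. Hence $\pm[\partial D] \in Y_j$ and $\rho(p_D) \in \Theta'$. Choose $n$ such that $p_D^n$ is unipotent on $V$. On $\Lambda$, the operator $p_D^n-1$ is the sum of the invertible operator $1 \otimes (\rho(p_D)^n-1)$ and a
nilpotent operator commuting with it. It is therefore invertible.

Apply Lemma \ref{lemma:lift} to the group $J$ and the complex $\Z$ indexed by $\oD$. We find that $\HH_*(J;\Lambda)$ is assembled by long exact sequences from groups $\HH_*(J_D;K_D \otimes \Lambda)$. The element $p_D$ is central in the stabilizer $J_D$ and acts trivially on $K_D$. Thus $p_D^n-1$ acts on these groups both as zero and invertibly, and so
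$\HH_*(J;\Lambda) = 0$.

By the Wang sequence, $p_{D_0}-1$ is invertible on each $\HH_q(B_{j+1};\Lambda)$. It follows that $\HH_0(B_j/B_{j+1};\HH_q(B_{j+1};\Lambda)) = 0$ for all $q$. The Hochschild--Serre spectral sequence now shows that the vanishing range for $B_j$ is one larger than that for $B_{j+1}$, proving \eqref{eqn:birmanvanish}.
\end{proof}

\subsection{Trading genus for holes}

\begin{proof}[Proof of Proposition \ref{proposition:many}]
We induct on $h = h(S)$, for all $r$ and $f$ at once. The case $h=0$ is Lemma \ref{lemma:birman} with $K = \Z$ and $j=2$. Let $h \geq 1$, and suppose that $M = \HH_k(\cI;V)$ is not $\Theta$-small. Let $M_0$ be a uniform $N$-submodule of the quotient of $M$ by its $\Theta$-small elements. Every element of $\Theta$ is then active.
We will reach a contradiction by proving that $M$ is negligible.

\begin{step}{1}
The inactive directions lie in finitely many isotropic subspaces.
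\end{step}

For $y \in C$, let $L_y \subset C^{\perp}/C$ be spanned by the images of those $v \in C^{\perp}$ for which $E(y,v)$ is inactive. If $y \in Y$, then $\tau_y$ is active, so Lemma \ref{lemma:uniform}(a) and \eqref{eqn:commutator} show that $L_y$ is isotropic.
Since $\tau_{c_1+c_2}$ is active, \eqref{eqn:sum} and \eqref{eqn:holes} show that $E(c_1,c_2)$ is active. The same reasoning then gives $L_{c_1} \perp L_{c_2}$, so $L_{c_1} \cap L_{c_2}$ is isotropic.

Let $\oS$ be obtained by capping $e_3,\ldots,e_r$. Let $X$ be the set of its odd holes and fix $w \in X$. Call a vertex $D$ of $\cD_w(X)$ an {\em $s$-disk} if $|D|=s$. Call a $2$-disk {\em bad} if the class of its boundary in $C^{\perp}/C$ lies in $L_{c_1} \cap L_{c_2}$ or in some $L_y$ with $y \in Y$, and {\em good} otherwise.
Let $\cP'$ be obtained from $\cD_w(X)$ by deleting the bad $2$-disks. It is $G$-invariant. Let $\oK = \bigoplus \oK_D$ be the associated graded of its rank filtration.

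\begin{step}{2}
If $|D| = s \geq 3$, then $\oK_D$ has no homology in degrees below $\lfloor s/2 \rfloor$.
\end{step}

We have $\HH_i(\oK_D) = \widetilde{\HH}_{i-1}(\cP'_{<D})$. By Lemma \ref{lemma:connectivity}, the complex $\cD_w(X)_{<D}$ is $(s-4)$-connected and the link in it of a $2$-disk is $(s-5)$-connected. No two $2$-disks are adjacent, so Mayer--Vietoris shows that $\cP'_{<D}$ is $(s-5)$-acyclic.
Thus $\oK_D$ has no homology below degree $s-3$, which is enough if $s \geq 5$.

For $s=3$, we must show that $D$ contains a good $2$-disk. Let $a,b \subset D$ be the $2$-disks given by disjoint arcs from $w$ to the other two holes. Their boundary classes have intersection number $\pm 1$. The boundaries of the disks $T_{\partial a}^m(b)$ have classes $[\partial b] \pm 2m [\partial a]$, and no two of these are orthogonal. An isotropic subspace contains at most one of them, so by Step 1 the disk
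$T_{\partial a}^m(b)$ is good for all but finitely many $m$.

For $s=4$, we must show that the graph $\cP'_{<D}$ is connected. Since $\cD_w(X)_{<D}$ is connected, it is enough to join two $3$-disks $D',D'' \subset D$ that contain the same bad $2$-disk $a$. These correspond to arcs from $a$ to the other holes of $D$. We may assume that the two arcs are disjoint and end at different holes. Indeed,
the twists about such a pair of $3$-disks generate the mapping class group of the four-holed sphere $D \setminus a$ modulo boundary twists, so any two arcs are joined by a sequence of such pairs.

Extend the two arcs disjointly through $a$ to $w$, avoiding the arc that defines $a$. They then define $2$-disks $b' \subset D'$ and $b'' \subset D''$ lying in a common $3$-disk $D''' \subset D$. Set $t = T_{\partial a}^m$. For large $m$, the previous paragraph about $s=3$ shows that
\[D',\quad t(b'),\quad t(D'''),\quad t(b''),\quad D''\]
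is a path in $\cP'_{<D}$.

\begin{step}{3}
Let $\cP \subset \cP'$ be obtained by deleting the $(2h+2)$-disks. Then the cokernel of $\bH_k(\cP) \rightarrow M$ is negligible.
\end{step}

The holes $e_1$ and $e_2$ lie outside $X$. By Lemma \ref{lemma:connectivity}, the complex $\cD_w(X)$ is $(2h-1)$-connected and the links of its $2$-disks are $(2h-2)$-connected. Hence $\cP'$ is $(2h-2)$-acyclic, and in particular $(h-1)$-acyclic. By Step 2, the pair $(\cP',\cP)$ has no homology below degree $h+1$, so $\cP$ is also $(h-1)$-acyclic.

The mapping cone $K$ of the augmentation of the chain complex of $\cP$ thus has no homology below degree $h+1$, and $B_3$ acts trivially on it. Lemma \ref{lemma:birman} with $j=3$ shows that $\bH_k(K)$ is $\Theta$-small, hence negligible. The cokernel embeds in $\bH_k(K)$.

\begin{step}{4}
The module $\bH_k(\cP)$ is negligible.
\end{step}

Apply the rank filtration, Lemma \ref{lemma:lift}, and Lemma \ref{lemma:uniform}. It suffices to show that for each lift $D$ of a vertex $\oD$ of $\cP$, the summand $\HH_k(\cI_D;K_D \otimes V)$ is small for a finite set of commuting active elements. Set $s = |\oD|$ and $m = m(D)$.
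The surface $S_D$ has $h(S_D) = h - \lfloor s/2 \rfloor$. It contains $r-m$ of the holes $e_i$, including $e_1$ and $e_2$. List them in their original order, with their original values of $f$.

Suppose that $s \geq 3$. By induction, $\HH_q(\SI(S_D);V)$ is $\Theta$-small for
\[q \leq (h - \lfloor s/2 \rfloor) + (r-m) - 2.\]
By Step 2 and Lemma \ref{lemma:lift}, the complex $K_D$ has no homology below degree $\lfloor s/2 \rfloor + m$. Lemma \ref{lemma:stratum} shows that the summand is $\Theta$-small.

Suppose now that $s=2$. Then $\partial D$ is an even hole of $S_D$. Let $c'$ be its class. Since $\oD$ is good, there is $i \in \{1,2\}$ such that the image of $c'$ lies outside $L_y$ for every $y \in Y \cup \{c_i\}$. Append $\partial D$ to the list, with $f$-value $i$. By induction, for
\[q \leq (h-1)+(r-m+1)-2\]
the module $\HH_q(\SI(S_D);V)$ is small for the set consisting of $\Theta$ and the $\tau_{y \pm c'}$ with $y \in Y \cup \{c_i\}$. By \eqref{eqn:sum}, \eqref{eqn:adjust}, and \eqref{eqn:holes} for $S_D$, we may replace $\tau_{y \pm c'}$ with $E(y,\pm c' + y/2)$. These elements lie in $U$ and commute, and they are active by the definition of $L_y$.
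Since $K_D$ has no homology below degree $m$, Lemma \ref{lemma:stratum} finishes the step.

Steps 3 and 4 show that $M$ is negligible. This is impossible, since $M_0$ is a subquotient of $M$.
\end{proof}

\section{One even hole}
\label{section:one}

We now use the case $r=2$ of Proposition \ref{proposition:many} to control all pushes of a single hole.

\begin{proposition}
\label{proposition:one}
Let $c$ be the class of an even hole $e$ of $S$, and let $k \leq h(S)-1$. Then $\HH_k(\SI(S);V)$ is $E(c,v)$-small for every $v \in C^{\perp}$.
\end{proposition}
\begin{proof}
We induct on $h = h(S)$, the case $h=0$ being vacuous. Set $M = \HH_k(\cI;V)$. This time take $U = \{E(c,v) \mid v \in C^{\perp}\}$, with $N = U \cap \Gamma(S)$ and $G = \rho^{-1}(N)$. Suppose that $M$ is not $E(c,v_0)$-small. Commutators in $U$ are rational powers of $\tau_c$ and $M$ is $\tau_c$-small, so the $E(c,v_0)$-small elements form an
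$N$-submodule. In the quotient, choose a uniform submodule $M_0$ on which some positive power of $\tau_c$ acts trivially. We again prove that $M$ is negligible.

\begin{step}{1}
The odd holes can be partitioned into nonempty sets $X_1$ and $X_2$ of even size such that $E(c,[\gamma])$ is active whenever $\gamma$ surrounds exactly two holes, one from each set.
\end{step}

Let $L$ be the set of $v \in C^{\perp}$ with $E(c,v)$ inactive. It is closed under rational scaling. Let $v,v' \in L$. For sufficiently divisible $n$, the elements $E(c,nv)$ and $E(c,nv')$ act on $M_0$ commuting with $N$, and their product acts as $E(c,n(v+v'))$. Their fixed submodules are nonzero and so intersect nontrivially.
Thus $L$ is a subspace. It misses $v_0$. It contains $c$, and Proposition \ref{proposition:many} with $r=2$ shows that it contains the classes of the other even holes.

Identify $C^{\perp}/C$ with $H(S_0)$, where $S_0$ is obtained by capping all even holes. There is a surjection $\lambda\colon \HH_1(\Sigma(S_0)) \rightarrow \Z$ whose rational extension vanishes on $L/C$. Mod $2$, it is given by intersection with a nonempty proper set $X_1$ of odd holes of even size. Let $X_2$ be the complement.
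For $\gamma$ as in the statement, $\lambda([\gamma])$ is odd, so $[\gamma] \notin L$.

\begin{step}{2}
The module $M$ is negligible.
\end{step}

We may assume that $|X_2| \geq h+1$. Choose $w \in X_1$ and set $X = \{w\} \cup X_2$. Lemma \ref{lemma:connectivity} shows that $\cD_w(X)$ is $(h-1)$-connected, so $\bH_k(\cD_w(X))$ surjects onto $M$. Consider the summand for a disk $D$ in the rank filtration. By \eqref{eqn:rankbound}, the complex $K_D$ has no homology below degree $|D|-2$.
We may therefore assume that $|D| \leq k+2 \leq h+1$. Then $S_D$ contains holes from both $X_1$ and $X_2$.

If $|D|=2$, then $E(c,[\partial D])$ is active. Apply Proposition \ref{proposition:many} to the holes $e$ and $\partial D$ of $S_D$. Together with \eqref{eqn:sum} and \eqref{eqn:holes}, it shows that $\HH_q(\SI(S_D);V)$ is $E(c,[\partial D])$-small for $q \leq h-1$.

If $|D| \geq 3$, choose a curve $\gamma$ in $S_D$ as in Step 1. For $q \leq k - |D| + 2$ we have
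$q \leq h - \lfloor |D|/2 \rfloor - 1 = h(S_D)-1$. By induction, $\HH_q(\SI(S_D);V)$ is $E(c,[\gamma])$-small.

In both cases Lemma \ref{lemma:stratum} shows that the summand is small for an active element. Lemma \ref{lemma:uniform} now shows that $M$ is negligible, a contradiction.
\end{proof}

\section{The homology of the abelian cover}
\label{section:cover}

We return to the notation $e, c, S', \oS, B, F, A$ of \S \ref{section:capping}. Assume that $h = h(S) \geq 1$ and that Theorem \ref{theorem:general} holds for $S'$. Write $\cI' = \SI(S')$.

\subsection{The coefficient module}

By the Birman exact sequence \cite[\S 4.2]{Primer}, the group $B$ has finite index in $\pi_1(\oS) \times \langle T_e \rangle$. No nontrivial power of $T_e$ lies in $F$, so $F$ embeds in $\pi_1(\oS)$ and is free. Define
\[\oV = \HH_0(F;V) \quad \text{and} \quad \cC = \HH_1(F;V).\]
Up to a finite cover, $F$ is the fundamental group of the part of the universal abelian cover of $\Sigma(\oS)$ lying over $\oS$. Thus $\cC$ is our analogue of the module in \cite{MPAbelian}. The group $B\cI/F = A \times \cI'$ acts on $\oV$ and $\cC$.
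Since $F$ is free, the Hochschild--Serre spectral sequence has two rows and gives $A$-equivariant exact sequences
\begin{equation}
\label{eqn:tworow}
\HH_{j+2}(\cI';\oV) \longrightarrow \HH_{j}(\cI';\cC) \longrightarrow \HH_{j+1}(\cI;V) \longrightarrow \HH_{j+1}(\cI';\oV).
\end{equation}

\begin{lemma}
\label{lemma:tame}
Let $A'$ be a finite-index subgroup of $A$ that is normal in $\Gamma(S)$. Then each $\HH_i(A';\cC)$ is a tame $\SMod(S')$-module.
\end{lemma}
\begin{proof}
Let $B'<B$ be the preimage of $A'$. The spectral sequence of $F \lhd B'$ gives an exact sequence
\[\HH_{i+2}(A';\oV) \longrightarrow \HH_i(A';\cC) \longrightarrow \HH_{i+1}(B';V).\]
The outer terms are finitely generated since $A'$ and $B'$ have finite classifying spaces. Let $\gamma$ be a curve in $S'$ and set $t = T_\gamma^2$. We must show that the outer terms are $t$-small.

The group generated by $A'$ and $\rho(t)$ is unipotent, so $A'$ has a central series on whose quotients $t$ acts trivially. Taking homology one quotient at a time with the Hochschild--Serre spectral sequence, $t$ acts at each stage only through the coefficients. Hence $\HH_*(A';\oV)$ is $t$-small.

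Let $\gamma'$ be any curve in $S$ with the same image as $\gamma$ in $\oS$. Then $T_\gamma^2$ and $T_{\gamma'}^2$ agree modulo $B$. Since $B/B'$ is a finite normal subgroup of $\SMod(S)/B'$, some $T_{\gamma}^{2n}$ and $T_{\gamma'}^{2n}$ agree modulo $B'$. If $\gamma$ is boundary-parallel in $\oS$, take $\gamma'$ to be a hole. Its twist is central,
so we are done. If $\gamma$ is essential in $\oS$, the action of $B'$ on the tree of lifts gives an exact sequence
\[\bigoplus\nolimits_{\text{vertices } v} \HH_{i+1}(B'_v;V) \longrightarrow \HH_{i+1}(B';V) \longrightarrow \bigoplus\nolimits_{\text{edges } \varepsilon} \HH_{i}(B'_\varepsilon;V),\]
with sums over orbit representatives. The twist $T_{\gamma'}$ fixes the vertex $\gamma'$ and the edges at it, and centralizes their stabilizers. A power of $t$ therefore acts on the corresponding summands through the action of a power of $T_{\gamma'}$ on $V$. Every summand is thus $t$-small.
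\end{proof}

\subsection{Finiteness}

The following is our version of \cite[Theorem A]{MPAbelian}.

\begin{proposition}
\label{proposition:cover}
The group $\HH_j(\cI';\cC)$ is finitely generated for $j \leq h-2$.
\end{proposition}
\begin{proof}
We induct on $j$. Set $Q = \HH_j(\cI';\cC)$.

\begin{claim}{1}
Some finite-index subgroup $A' < A$ that is normal in $\Gamma(S)$ acts nilpotently on $Q$.
\end{claim}

The module $\oV$ is tame. By \eqref{eqn:tworow}, the inductive hypothesis, and our assumption on $S'$, the groups $\HH_i(\cI;V)$ are finitely generated for $i \leq j$. Lemma \ref{lemma:module} then shows that $M = \HH_{j+1}(\cI;V)$ has a finite generating set over $\Z[\Gamma(S)]$.
Let $M_1$ be the $A$-submodule that this set generates. By Proposition \ref{proposition:one}, the module $M$ is $u$-small for every $u \in A$. Since $A$ is polycyclic, it is a product of finitely many cyclic subgroups, so $M_1$ is a finitely generated abelian group.

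Lemma \ref{lemma:nilpotent} applies to $M_1$. By \eqref{eqn:agens} and tameness, it also applies to $\oV$. We get a finite-index subgroup $A'$ acting nilpotently on both, which we may take to be characteristic in $A$ and hence normal in $\Gamma(S)$. The power of its augmentation ideal that kills $M_1$ also kills every $\Gamma(S)$-translate of $M_1$,
so it kills $M$. The claim now follows from \eqref{eqn:tworow}.

\begin{claim}{2}
The coinvariants $Q_{A'}$ are finitely generated.
\end{claim}

There are two spectral sequences converging to $\HH_*(A' \times \cI';\cC)$. The first has terms $\HH_p(\cI';\HH_q(A';\cC))$. By Lemma \ref{lemma:tame} and our assumption on $S'$, these are finitely generated for $p \leq h-2$, so $\HH_j(A' \times \cI';\cC)$ is finitely generated. The second has terms
$\HH_p(A';\HH_q(\cI';\cC))$, and by induction those with $q<j$ are finitely generated. Hence so is the term $Q_{A'}$ in position $(0,j)$.

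Let $\mathfrak{a}$ be the augmentation ideal of $A'$. Each $\mathfrak{a}^i Q/\mathfrak{a}^{i+1} Q$ is a quotient of $\HH_1(A')^{\otimes i} \otimes Q_{A'}$, so the two claims prove the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:cap}]
Let $0 \leq k \leq h-1$. By \eqref{eqn:tworow} and Proposition \ref{proposition:cover}, the map $\HH_k(\cI;V) \rightarrow \HH_k(\cI';\oV)$ has finitely generated kernel. Its composite with $\HH_k(\cI';V) \rightarrow \HH_k(\cI;V)$ is induced by the quotient map $V \rightarrow \oV$.
The cokernel of this composite embeds in $\HH_{k-1}(\cI';\ker(V \rightarrow \oV))$, which is finitely generated because the coefficients are tame. The theorem follows.
\end{proof}

\part{The action of transvections}
\label{part:3}

It remains to prove Theorem \ref{theorem:transvection}. Throughout this part, $S$ has $2g+2$ odd holes and no even holes, where $g \geq 2$. Fix holes $w_1$ and $w_2$, and let $X$ be the set of the other $2g$ holes. Call $x \in \HH_1(\Sigma(S))$ {\em admissible} if it reduces mod $2$ to $\{w_1,w_2\}$.
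In \S \ref{section:orthogonal} we attach a highly connected complex to each admissible class, and in \S \ref{section:final} we study its equivariant homology.

\section{Disks orthogonal to a homology class}
\label{section:orthogonal}

For admissible $x$, let $\cF_x$ be the full subcomplex of $\cD(X)$ on the disks $D$ with $x \perp H_D$. We study it with circle-valued functions, in the spirit of Hatcher's treatment \cite{Hatcher} of the complex of cycles of \cite{BBM}.

\begin{proposition}
\label{proposition:orthogonal}
The complex $\cF_x$ is $(g-2)$-connected.
\end{proposition}
\begin{proof}
Let $\iota$ be the deck involution of $\Sigma = \Sigma(S)$. Regard the holes as marked points of the sphere $\Sigma/\iota$ and as fixed points of $\iota$. Let $\cM$ be the set of smooth maps $f\colon \Sigma \rightarrow \R/\Z$ that induce $\omega(x,-)$ on $\HH_1$, satisfy $f \circ \iota = -f$, vanish on $X$, and equal $1/2$ at $w_1$ and $w_2$.

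To construct such a map, integrate an anti-invariant closed $1$-form starting at a point of $X$. The integral between two branch points is half the period of a curve surrounding them, so admissibility gives the required values. Two elements of $\cM$ differ by a unique anti-invariant real-valued function. Thus $\cM$ is an affine space.

\begin{step}{1}
Each $f \in \cM$ and regular value $0<\epsilon<1/2$ determine a $(g-2)$-connected full subcomplex $\cF(f,\epsilon)$ of $\cF_x$.
\end{step}

Let $R(f,\epsilon)$ be the image of $f^{-1}([-\epsilon,\epsilon])$ in the sphere. This subsurface contains $X$ and misses the $w_i$. Each of its boundary circles has two lifts, distinguished by the sign of $f$, and so has an even number of marked points on each side. Add to $R(f,\epsilon)$ all unmarked topological disks bounded by its boundary circles, and call the result $\widehat{R}$.

Over $R(f,\epsilon)$ the map $f$ lifts to $\R$, so $x$ is orthogonal to the homology of the preimage of $R(f,\epsilon)$. The same is then true for $\widehat{R}$. Let $\cF(f,\epsilon) \subset \cF_x$ be spanned by the vertices of $\cD(X)$ that can be isotoped into $\widehat{R}$. It can only grow when $R(f,\epsilon)$ grows.

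This complex is a join, with one factor for each component of $\widehat{R}$ that meets $X$. Such a component contains an even number $2m_i$ of marked points, and $\sum m_i = g$. If the component has one boundary circle, then its factor is a cone. Otherwise its factor is $(2m_i-3)$-connected by Lemma \ref{lemma:connectivity}. In either case it is $(m_i-2)$-connected, so the join is $(g-2)$-connected.

\begin{step}{2}
For $0 \leq n \leq g-2$, every simplicial map $\psi$ from a triangulated $n$-sphere to $\cF_x$ is nullhomotopic.
\end{step}

Realize the vertices by disks with geodesic boundary for a hyperbolic metric on the punctured sphere. For each simplex $\sigma$ of the $n$-sphere, there is $f_\sigma \in \cM$ that vanishes over all disks of $\psi(\sigma)$. Indeed, over each maximal disk any $f \in \cM$ lifts to an anti-invariant real function, and we can subtract an extension of these lifts.

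Assign $f_\sigma$ to the barycenter of $\sigma$, extend affinely over the barycentric subdivision, and cone off in $\cM$. This gives a continuous family $f_u$ indexed by the $(n+1)$-ball. If $u$ lies in the closed barycentric star of a vertex $v$ of the $n$-sphere, then $f_u$ vanishes over $\psi(v)$.

Set $\delta = 1/(2n+6)$. Choose a triangulation of the ball that refines the one on its boundary and on each simplex of which $f_u$ varies uniformly by less than $\delta/3$. Subdivide it barycentrically. The vertices $u$ then have labels $i(u) \in \{1,\ldots,n+2\}$, with adjacent vertices labeled differently. Choose a regular value $\epsilon_u$ of $f_u$ within $\delta/3$ of $i(u)\delta$.
If $u$ and $u'$ are adjacent and $i(u)<i(u')$, then $R(f_u,\epsilon_u) \subset R(f_{u'},\epsilon_{u'})$. Assign to each simplex the complex $\cF(f_u,\epsilon_u)$, where $u$ is its vertex with the largest label. The complex assigned to a simplex then contains those assigned to its faces.

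For each boundary vertex $u$, choose an original vertex $v(u)$ whose closed barycentric star contains $u$. The map $u \mapsto \psi(v(u))$ is simplicial and homotopic to $\psi$, and it takes each boundary simplex into its assigned complex. The assigned complexes are $n$-connected by Step 1, so this map extends over the ball one skeleton at a time.
\end{proof}

\section{Transvections act quasi-unipotently}
\label{section:final}

We now prove Theorem \ref{theorem:transvection}. Assume that Theorem \ref{theorem:general} holds whenever $h<g$. Let $k \leq g-2$ and $M = \HH_k(\cI;V)$. We must show that $M$ is $\tau_x$-small for each admissible $x$. By Proposition \ref{proposition:orthogonal}, the map $\bH_k(\cF_x) \rightarrow M$ is surjective.

\subsection{What induction gives}

Let $\cF_x^p$ be the subcomplex of simplices whose outer system has rank at most $p+1$. Call a system a {\em matching} if each of its disks has exactly two holes. If $\phi$ is a system in $\cF_x$, then $x \in C(S_\phi)^{\perp}$ by Lemma \ref{lemma:subsurface}. Our assumption and Corollary \ref{corollary:fgsmall} give:
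\begin{equation}
\label{eqn:inductive}
\text{$\HH_q(\SI(S_\phi);V)$ is $\tau_x$-small for $q \leq h(S_\phi)-2$.}
\end{equation}

\begin{lemma}
\label{lemma:matching}
In the rank filtration of $\cF_x$, the summand $\HH_i(\cI_\phi;K_\phi \otimes V)$ is $\tau_x$-small if $i \leq g-3$, or if $i = g-2$ and $\phi$ is not a matching.
\end{lemma}
\begin{proof}
Let $\rk \phi = p+1$. By \eqref{eqn:rankbound}, the complex $K_\phi$ has no homology below degree $p$. By \eqref{eqn:drop}, we have $h(S_\phi) \geq g-p-1$, with equality only for matchings. Apply \eqref{eqn:inductive} and Lemma \ref{lemma:stratum}.
\end{proof}

This proves the theorem for $k \leq g-3$. From now on let $k = g-2$.

\subsection{Classes supported on a matching}

Let $\mu$ be a matching in $\cD(X)$ with $p+1$ disks, where $0 \leq p \leq g-2$. Set
\[q = k-p = h(S_\mu)-1.\]
This is one degree beyond \eqref{eqn:inductive}, but it is within the range of Theorem \ref{theorem:cap} and Proposition \ref{proposition:one}.

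Let $\Delta_\mu$ be the union of the $\cI$-translates of the closed $p$-simplex $\mu$, and let $\partial \Delta_\mu$ be its $(p-1)$-skeleton. We have an exact sequence of $\Gamma(S_\mu)$-modules
\begin{equation}
\label{eqn:delta}
\bH_k(\partial \Delta_\mu) \longrightarrow \bH_k(\Delta_\mu) \longrightarrow \HH_q(\cI_\mu;V) \longrightarrow \bH_{k-1}(\partial \Delta_\mu).
\end{equation}
Let $M_\mu$ be the image of $\bH_k(\Delta_\mu)$ in $M$. It does not depend on $x$, which will let us change $x$ during the proof. Let $M_x^p$ be the image of $\bH_k(\cF_x^p)$ in $M$.

\subsection{The proof}

\begin{proof}[Proof of Theorem \ref{theorem:transvection}]
We have $M_x^{-1} = 0$, and \eqref{eqn:rankbound} gives $M_x^{g-2} = M$. We prove by induction on $p$ that $M_x^p$ is $\tau_x$-small for every admissible $x$. Fix $0 \leq p \leq g-2$ and assume this for $p-1$.

Consider a matching $\mu$ with $p+1$ disks. It uses at most $2g-2$ holes of $X$. We can therefore choose a disk $a \in \mu$ and a vertex $D \supset a$ of $\cD(X)$ with $|D|=3$ that is disjoint from $\nu = \mu \setminus \{a\}$. Let $a' \subset D$ be another disk with two holes, chosen so that the classes
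$\alpha = [\partial a]$ and $\alpha' = [\partial a']$ have $\omega(\alpha,\alpha') = \pm 1$. These classes span $H_D$. Set
\[\mu' = \nu \cup \{a'\} \quad \text{and} \quad \phi = \nu \cup \{D\}.\]

\begin{claim}{1}
If $x$ is admissible and $\phi$ lies in $\cF_x$, then $M_\mu$ is $\tau_x$-small.
\end{claim}

Let $Q$ be the quotient of $\bH_k(\cF_x,\cF_x^{p-1})$ by its $\tau_x$-small elements. It is a module over the class-$2$ nilpotent group $N = \Gamma(S) \cap \{E(x,v) \mid v \perp x\}$. It suffices to prove that the natural map $\HH_q(\cI_\mu;V) \rightarrow Q$ is zero. Indeed, each element of $M_\mu$ is then carried into
$M_x^{p-1}$ by some $(\tau_x^n-1)^n$.

Consider the maps
\[\HH_q(\SI(S_\phi);V) \longrightarrow \HH_q(\SI(S_\mu);V) \longrightarrow \HH_q(\cI_\mu;V).\]
The surface $S_\phi$ is obtained from $S_\mu$ by cutting along an arc from the even hole $\partial a$ to an odd hole. By Theorem \ref{theorem:cap}, the first map has finitely generated cokernel. This cokernel is zero if $q=0$, and it is $\tau_x$-small by Corollary \ref{corollary:fgsmall} for $S_\phi$ if $q \geq 1$. The second map has $\tau_x$-small cokernel by
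\eqref{eqn:inductive} and the spectral sequence in the proof of Lemma \ref{lemma:stratum}. Since $Q$ has no nonzero $\tau_x$-small elements, we only need to show that each $u \in \HH_q(\SI(S_\phi);V)$ maps to zero in $Q$.

A relative $p$-cycle $\zeta$ of $(\cF_x,\cF_x^{p-1})$ that is fixed by $\SMod(S_\phi)$ determines a class $u \times \zeta \in Q$. This class is additive in $\zeta$ and vanishes if $\zeta$ bounds a fixed chain. The image of $u$ is $u \times \mu$. With suitable orientations,
\[\partial\big([D,a,\nu] - [D,a',\nu]\big) = \mu - \mu' + \sum_{b \in \nu} \pm \big([D,a,\nu \setminus b] - [D,a',\nu \setminus b]\big).\]
The term for $b$ is a cycle in $K_{\phi \setminus b}$. The system $\phi \setminus b$ has rank $p+1$ and is not a matching, so by Lemma \ref{lemma:matching} this term contributes zero to $Q$. We conclude that
\[u \times \mu = u \times \mu'.\]

The left side comes from $\HH_q(\SI(S_\mu);V)$, so it is $E(\alpha,x)$-small by Proposition \ref{proposition:one}. In the same way, the right side is $E(\alpha',x)$-small. By \eqref{eqn:commutator}, the commutator of $E(x,\alpha)$ and $E(x,\alpha')$ is $\tau_x^{\pm 4}$. Lemma \ref{lemma:heisenberg} shows that $u \times \mu$ is $\tau_x$-small, and hence zero.

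\begin{claim}{2}
If $x$ is admissible and $\mu$ lies in $\cF_x$, then $M_\mu$ is $\tau_x$-small.
\end{claim}

Both holes of $a'$ lie in $X$, so $\omega(x,\alpha')$ is even. There is thus an even integer $m$ such that $x_0 = x - m\alpha$ is orthogonal to $\alpha'$. The class $x_0$ is admissible and $\phi$ lies in $\cF_{x_0}$. By Claim 1, the module $M_\mu$ is $\tau_{x_0}$-small.

Let $M'_\mu \subset M_\mu$ be the image of $\bH_k(\partial \Delta_\mu)$. It lies in $M_x^{p-1}$, so it is $\tau_x$-small. By \eqref{eqn:delta}, the quotient $M_\mu/M'_\mu$ is a subquotient of $\HH_q(\cI_\mu;V)$. Proposition \ref{proposition:one} and Lemma \ref{lemma:stratum} show that it is $E(\alpha,v)$-small for every
$v \in C(S_\mu)^{\perp}$. By \eqref{eqn:sum},
\[\tau_x = \tau_{x_0} E(\alpha, m x_0 + m^2 \alpha/2),\]
and the two factors commute. Hence $M_\mu/M'_\mu$ is $\tau_x$-small by \eqref{eqn:adjust}, which proves the claim.

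\begin{claim}{3}
If $x$ is admissible, then $M_x^p$ is $\tau_x$-small.
\end{claim}

Let $z \in \bH_k(\cF_x^p)$. Its image in $\bH_k(\cF_x^p,\cF_x^{p-1})$ has finitely many nonzero components, indexed by systems of rank $p+1$. By Lemma \ref{lemma:matching}, those not indexed by matchings are $\tau_x$-small. For a matching $\mu$, the same lemma applied to the faces of $\mu$ shows that the last term of \eqref{eqn:delta} is $\tau_x$-small.
For sufficiently divisible $n$, the element $(\tau_x^n-1)^n z$ is therefore a sum of classes coming from $\bH_k(\cF_x^{p-1})$ and from various $\bH_k(\Delta_\mu)$ with $\mu$ in $\cF_x$. Its image in $M$ is $\tau_x$-small by the inductive hypothesis and Claim 2. Thus so is the image of $z$.

This completes the induction, and with it the proofs of all the main theorems.
\end{proof}

\end{document}
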